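\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{classic}{Theorem}
\newtheorem*{remark}{Remark}

\title{A Gibbard--Satterthwaite theorem independent of the number of alternatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a voting rule for $n$ voters which is $\epsilon$-far from all dictatorships and all two-valued rules can be manipulated by a single voter with probability at least $\epsilon^{O(1)}/\sqrt n$, however many alternatives there are. This answers a question of Isaksson, Kindler and Mossel. The bound holds, with the same absolute constants, whenever the voters are independent and each follows her own Plackett--Luce distribution.

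As a corollary, for uniformly random rankings of $m$ alternatives and fixed $\epsilon$, we determine the least possible probability of manipulation, expected number of manipulators, and total manipulation power. Their orders of magnitude are $1/\sqrt n$, $1$ and $1/m$ respectively.\\

\textbf{Keywords:} manipulation, stability, dictatorship, Plackett--Luce model.
\end{abstract}

\section{Introduction}
\subsection{Background}
This paper concerns the stability of the Gibbard--Satterthwaite theorem when the number of alternatives is large.

Each of $n$ voters submits a ranking of $m\ge3$ alternatives, and a \emph{rule} $f$ turns the resulting \emph{profile} $x=(x_1,\ldots,x_n)$ into a winner $f(x)$. Voter $j$ \emph{can manipulate} at $x$ if, by changing only her own ranking, she can obtain a winner which $x_j$ places above $f(x)$. A rule is \emph{strategyproof} if this never happens. For a non-empty set $H$ of alternatives, let $\tp_H(\sigma)$ be the element of $H$ placed highest by the ranking $\sigma$. A \emph{dictatorship} is a rule of the form $x\mapsto\tp_H(x_j)$. A rule is \emph{two-valued} if it takes at most two values.

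\begin{classic}[Gibbard \cite{Gibbard}, Satterthwaite \cite{Satterthwaite}]
Every strategyproof rule is a dictatorship or is two-valued.
\end{classic}

Friedgut, Kalai, Keller and Nisan \cite{FKKN} asked how often a rule must be manipulable if it is $\epsilon$-far from these exceptions and the profile is uniformly random. They defined the \emph{manipulation power} $M_j(f)$ to be the probability that a uniformly random misreport benefits voter $j$. For $m=3$ they proved that $\sum_jM_j(f)=\Omega(\epsilon^6)$, and they conjectured an extension to larger $m$, with perhaps a polynomial loss in $m$. Dobzinski and Procaccia \cite{DP} obtained the bound $\epsilon/m^8$ for Pareto optimal rules with two voters. Isaksson, Kindler and Mossel \cite{IKM} showed that for $m\ge4$, a neutral rule (one that commutes with renaming the alternatives) is manipulable with probability at least $10^{-4}\epsilon^2n^{-3}m^{-30}$. Finally, Mossel and R\'acz \cite{MR} treated all rules, obtaining $10^{-39}\epsilon^{15}n^{-67}m^{-166}$.

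All of the bounds for general $m$ tend to zero as $m$ grows. This matters when the alternatives are committees or schedules, since there are then exponentially many of them. Isaksson, Kindler and Mossel asked whether the probability of manipulation has to decrease with $m$ at all. Both \cite{IKM} and \cite{MR} also ask for the tight bounds, and for results about non-uniform distributions.

Our goal is to show that no decrease occurs. As far as we know, this is new even for two voters. The proof is also insensitive to the popularity of the alternatives, so it covers a standard family of non-uniform distributions, with no dependence on their parameters.

Parts of the proof resemble the proof of the stability theorem of Ellis, Filmus and Friedgut \cite{EFF} for Boolean functions on $S_n$. They encode their function by a matrix, and cut the matrix into blocks whose contributions are independent. By examining two samples from each block, they show that a product of two deviation probabilities is small, so that one of the blocks is nearly constant. They then locate a single `strong line' of the matrix, which turns out to be the dictator. Like them, we use independent blocks and look for a single line, in a matrix whose rows are voters and whose columns are alternatives. The statements of \cite{EFF} are not needed.

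Several ideas are borrowed from other work. Describing a rule by the options left open to each voter goes back to Barber\`a and Peleg \cite{BP}, and `local dictators' play a central part in \cite{MR}. The use of Harris' inequality \cite{Harris} to show that irrelevant alternatives have little effect is from \cite{FKKN}. The square root in Theorem~\ref{thm:main} follows Talagrand \cite{Talagrand}; martingales were applied to such quantities by Eldan and Gross \cite{EG}.

The rest of this section contains our notation, our results and an overview. Section~\ref{sec:proof} proves the main theorem. Section~\ref{sec:uniform} applies it to uniform rankings and shows that the resulting bounds are tight.

\subsection{Notation}
The voters are $[n]=\{1,\ldots,n\}$ and the alternatives are $[m]$. Fix arbitrary positive weights $w_{ja}$. Let $t=(t_{ja})$ be an $n\times m$ matrix of independent exponential random variables, $t_{ja}$ having rate $w_{ja}$. We call the entries \emph{times}. Voter $j$ ranks the alternatives in order of increasing time, the earliest being her favourite. This is the \emph{Plackett--Luce} model \cite{Luce,Plackett}; equal weights give uniform rankings. Note that $\tp_H(x_j)$ equals $a\in H$ with probability $w_{ja}/\sum_{b\in H}w_{jb}$, and that $\min_{b\in H}t_{jb}$ is exponential and independent of $\tp_H(x_j)$.

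We regard functions of the profile as functions of $t$, and $\|\cdot\|$ denotes the $L^2$ norm. The distance between two rules is the probability that they differ, and \emph{$\epsilon$-far} means at distance at least $\epsilon$. For $Y\subset[m]$, we write $t_Y$ for the submatrix formed by the columns in $Y$. We put $g_a=\one_{f=a}$. The constants implied by $O(\cdot)$ and $\Omega(\cdot)$ are always absolute.

A \emph{choice of menus} assigns to each voter $j$ a non-empty set $H_j\subset[m]$, which may depend on the rankings of the other voters but not on $x_j$. Given such a choice, we put
\[ f_j(x)=\tp_{H_j}(x_j),\qquad s(x)=|\{j: f(x)\ne f_j(x)\}|,\qquad \kappa=\EE\sqrt s. \]

\subsection{Main result}
Our main theorem says that a rule which usually looks like a dictatorship to each voter separately must be close to one of the two exceptional types.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ such that the following holds for all $n$, $m$ and all positive weights. If $f$ is $\epsilon$-far from every dictatorship and every two-valued rule, then for every choice of menus,
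\[ \EE\sqrt{s}\ \ge\ c_0\,\epsilon^{216}. \]
\end{theorem}

If $H_j$ is the set of all outcomes that voter $j$ can bring about, then $s(x)$ is exactly the number of voters who can manipulate at $x$. Since $\sqrt s\le\min\{s,\sqrt n\,\one_{s>0}\}$, we obtain the following.

\begin{corollary}\label{cor:main}
Under the hypotheses of Theorem~\ref{thm:main}, the probability that some voter can manipulate is at least $c_0\epsilon^{216}/\sqrt n$, and the expected number of voters who can manipulate is at least $c_0\epsilon^{216}$.
\end{corollary}

For uniform rankings we can use the weaker hypothesis of \cite{MR}, and we can also treat manipulation power.

\begin{theorem}\label{thm:uniform}
Suppose that the rankings are uniform and that $f$ is $\epsilon$-far from every strategyproof rule. Then
\begin{enumerate}[(a)]
\item some voter can manipulate with probability $\Omega(\epsilon^{216}/\sqrt n)$;
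\item the expected number of voters who can manipulate is $\Omega(\epsilon^{216})$;
\item $\sum_jM_j(f)=\Omega(\epsilon^{216}/m)$.
\end{enumerate}
For every $m\ge3$ and every $n$ larger than an absolute constant, each of these bounds is attained up to an absolute constant factor by a rule with $\epsilon=1/4$.
\end{theorem}

We prove Theorem~\ref{thm:main} by contradiction. Let $c_1>0$ be a sufficiently small absolute constant, and put
\begin{equation}\label{eq:parameters}
\tau=\epsilon/150,\qquad \eta=10^{-8}\tau^{12},\qquad \beta=c_1\tau^6\eta,\qquad \delta=\beta^3.
\end{equation}
Since $\delta$ is a constant multiple of $\epsilon^{54}$, it is enough to refute the assumption
\begin{equation}\label{eq:assumption}
40\kappa^{1/4}\le\delta.
\end{equation}
This assumption implies that $\Pr[f\ne f_j]\le\kappa\le\delta$ for every $j$.

\subsection{Proof overview}
The arguments of \cite{IKM,MR} work with the boundaries between individual pairs of alternatives, and choosing a pair already costs a power of $m$. We work with whole blocks of columns instead.

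\subsubsection*{Part 1}
\textbf{Step 1 (Section~\ref{sec:restrictions}).} We show that each set $Y$ of alternatives has a \emph{champion}, determined by $t_Y$, and that the other members of $Y$ rarely win. We also show that whether $a$ wins is nearly determined by column $a$ and by which entries of each row precede the entry in column $a$.\\

\noindent\textbf{Step 2 (Section~\ref{sec:decomposition}).} We cut $t$ into three independent blocks $U_1,U_2,U_3$, each of which often contains the winner. A value $R$ of the third block wins when $(U_1,U_2)$ lies in a product set $A(R)$. A rectangle argument reminiscent of \cite{EFF} shows that these sets essentially form a chain. Hence some set is $O(\eta)$-close to $A(R)$ for a collection of values $R$ whose probability is \emph{linear} in $\eta$.

\subsubsection*{Part 2 (Section~\ref{sec:strong})}
The set $A(R)$ is nearly determined by comparing the times in $U_1,U_2$ with the times of the champion of $R$. If $A(R)$ and $A(R')$ are close, then the two champions must have nearly equal times in every row on which these sets depend. A coincidence in two rows has \emph{quadratically} small probability, which is too small for Step~2. So only one row matters, and the corresponding voter sometimes has three alternatives on her menu.

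\subsubsection*{Culmination (Section~\ref{sec:culmination})}
A menu containing $a$ is nearly unchanged when the other voters are resampled, keeping their comparisons with $a$. For three different alternatives, these resamplings together have a constant spectral gap. So the menu is nearly constant, and $f$ is close to a dictatorship.

\paragraph{Glossary of terminology} The projections $P_a,Q_{ab},K_\theta$ and \emph{close rows} are defined in Section~\ref{sec:matrix}, \emph{champions} in Lemma~\ref{lem:champion}, \emph{beating} and \emph{contested} values in Section~\ref{sec:decomposition}, and \emph{rich} menus in Lemma~\ref{lem:rich}.

\section{Proof of the main theorem}\label{sec:proof}
\subsection{Matrix representation}\label{sec:matrix}
This subsection collects facts about the matrix $t$ which do not involve $f$.

\begin{lemma}\label{lem:angle}
Let $K,K'$ be orthogonal projections on a Hilbert space, with $\|KK'\|\le\rho$. Then for every $v$,
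\[ (1-\rho)\|v\|^2\le\|v-Kv\|^2+\|v-K'v\|^2. \]
\end{lemma}
\begin{proof}
Put $N=\|Kv\|^2+\|K'v\|^2=\langle v,Kv+K'v\rangle$. Since $\|Kv+K'v\|^2\le(1+\rho)N$, the Cauchy--Schwarz inequality gives $N\le(1+\rho)\|v\|^2$. The right-hand side in the lemma is $2\|v\|^2-N$.
\end{proof}

We write $\phi=\sum_{S\subset[n]}\phi^S$ for the orthogonal (Efron--Stein) decomposition of a function with respect to the \emph{rows} of $t$; see \cite[Chapter 8]{ODonnell}. We use the following standard tensorization property \cite{Witsenhausen}. Suppose that $K=\bigotimes K_i$ and $K'=\bigotimes K_i'$ are products of conditional expectations on independent coordinates, and that $\|K_iK_i'\|\le\rho_i$ on functions of mean zero. Then $K$ and $K'$ preserve each component of the orthogonal decomposition, and $\|KK'\|\le\prod_{i\in S}\rho_i$ on the component indexed by $S$.

Let $\cF_a$ be the $\sigma$-algebra generated by column $a$ and by all the events $\{t_{jd}<t_{ja}\}$. Given $\cF_a$, the remaining entries of $t$ are still independent. Put $P_a=\EE[\,\cdot\mid\cF_a]$. Let $x^{ab}\in\{0,1\}^n$ record which voters prefer $a$ to $b$, and put $Q_{ab}=\EE[\,\cdot\mid x^{ab}]$.

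\begin{lemma}\label{lem:gap}
For distinct alternatives $a,b,c$ and every $\phi\in L^2$,
\begin{align*}
\|\phi-Q_{ab}\phi\|^2&\le4\left(\|\phi-P_a\phi\|^2+\|\phi-P_b\phi\|^2\right),\\
\Var\phi&\le16\left(\|\phi-P_a\phi\|^2+\|\phi-P_b\phi\|^2+\|\phi-P_c\phi\|^2\right).
\end{align*}
\end{lemma}
\begin{proof}
Condition on $x^{ab}$; the rows remain independent. By tensorization and Lemma~\ref{lem:angle}, the first inequality follows if we show that $\|P_aP_b\|\le1/\sqrt2$ on the mean-zero functions of a single row. We drop the row index. As $\|P_aP_b\|=\|P_bP_a\|$, we may assume that we have conditioned on $t_a<t_b$.

Realize each $t_d$ with $d\ne a,b$ as the first point of an independent Poisson process. Define the \emph{record} of an interval to be its length, together with the set of those $d$ whose process has a point in it. Then $P_a$ and $P_b$ condition on the records of $[0,t_a]$ and $[0,t_b]$ respectively. The time $t_a$ is exponential of rate $w_a+w_b$, and $t_b-t_a$ is an independent exponential of rate $w_b$. The latter is distributed as an exponential of rate $w_a+w_b$ plus an independent non-negative variable. So $[0,t_b]$ splits into three intervals with independent records $X_1,X_2,X_3$, where $X_1$ is the record of $[0,t_a]$ and $X_2$ has the same law as $X_1$.

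A mean-zero function $\psi$ of the record of $[0,t_b]$ is symmetric in $X_1$ and $X_2$. As in \cite{DKS}, the functions $\EE[\psi\mid X_1]$ and $\EE[\psi\mid X_2]$ are the projections of $\psi$ onto two orthogonal subspaces, and they have equal norms. Hence $\|P_a\psi\|^2\le\|\psi\|^2/2$, as required.

For one voter, we have $\Pr[t_a<t_b]=w_a/(w_a+w_b)$ and $\Pr[t_a<t_b,t_c]=w_a/(w_a+w_b+w_c)$. It follows that the events $\{t_a<t_b\}$ and $\{t_a<t_c\}$ have correlation $\sqrt{w_bw_c}/(w_a+w_b+w_c)\le1/2$. By tensorization and Lemma~\ref{lem:angle},
\[ \Var\phi\le2\left(\|\phi-Q_{ab}\phi\|^2+\|\phi-Q_{ac}\phi\|^2\right), \]
so the second inequality follows from the first.
\end{proof}

For $\theta\in(0,\infty)^n$ and a function $\phi$ of some submatrix $t_Y$, let $K_\theta\phi$ be the conditional expectation of $\phi$ given all the indicators $\one_{t_{id}<\theta_i}$ with $d\in Y$. Given two vectors $\theta,\theta'$, we call row $i$ \emph{$\gamma$-close} if $|\log\theta_i-\log\theta_i'|\le\gamma$. The next lemma says that a function which is nearly determined by both systems of thresholds can depend only on the close rows.

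\begin{lemma}\label{lem:thresholds}
Let $0<\gamma\le1$, and let $C$ be the set of $\gamma$-close rows. Then
\[ \sum_{S\not\subset C}\|\phi^S\|^2\le\frac4\gamma\left(\|\phi-K_\theta\phi\|^2+\|\phi-K_{\theta'}\phi\|^2\right). \]
\end{lemma}
\begin{proof}
Suppose that $\theta_i<\theta_i'$. For an exponential variable of rate $w$, the events of being less than $\theta_i$ and of being less than $\theta'_i$ have squared correlation $(e^{w\theta_i}-1)/(e^{w\theta_i'}-1)$. By convexity this is at most $\theta_i/\theta_i'$. We tensorize, first over the entries of each row and then over the rows. This shows that if $S\not\subset C$, then $\|K_\theta K_{\theta'}\|\le e^{-\gamma/2}\le1-\gamma/4$ on the component indexed by $S$. Apply Lemma~\ref{lem:angle} to each such component and sum.
\end{proof}

\subsection{Random restrictions}\label{sec:restrictions}
We now fix some columns of $t$ and study $f$ as a function of the others. Harris' inequality \cite{Harris} says that increasing functions of independent real variables have non-negative covariance. We need a version which tolerates errors.

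\begin{lemma}\label{lem:harris}
Let $\phi,\psi$ be $[0,1]$-valued functions of independent variables $\omega_1,\ldots,\omega_n$. Let $E_1,\ldots,E_n$ be $\{0,1\}$-valued functions of the same variables, and put $N=\sum_jE_j$ and $k=\EE\sqrt N$. Suppose that for each $j$ there are functions $\phi_j,\psi_j$ such that
\begin{enumerate}[(a)]
\item $|\phi-\phi_j|\le E_j$ and $|\psi-\psi_j|\le E_j$;
\item for any two settings $y,y'$ of the variables other than $\omega_j$, the functions $\phi_j(\cdot,y)$ and $\psi_j(\cdot,y')$ of $\omega_j$ have non-negative covariance.
\end{enumerate}
Then $\Cov(\phi,\psi)\ge-5\sqrt k$.
\end{lemma}
\begin{proof}
We may assume that $k\le1$. Let $\EE_j$ denote conditional expectation given $\omega_1,\ldots,\omega_j$, and let $\Delta_j=\EE_j-\EE_{j-1}$. Then $\Cov(\phi,\psi)=\sum_j\EE[\Delta_j\phi\,\Delta_j\psi]$.

Let $T$ be the first $j$ for which $\EE_j\sqrt N>1$, with $T=\infty$ if there is none. By Doob's maximal inequality, $\Pr[T<\infty]\le k$. The indicator $I_j=\one_{T\ge j}$ depends only on $\omega_1,\ldots,\omega_{j-1}$. By the Cauchy--Schwarz inequality, with the convention $0/0=0$,
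\[ (\EE_jE_j)^2\le\EE_j[\sqrt N]\cdot\EE_j[E_j/\sqrt N]. \]
Use this when $j<T$, and use $\EE_jE_j\le1$ when $j=T$. We get
\begin{equation}\label{eq:errors}
\sum_j\EE[I_j(\EE_jE_j)^2]\le\EE\sum_jE_j/\sqrt N+\Pr[T<\infty]\le2k.
\end{equation}

Put $r_j=\Delta_j(\phi-\phi_j)$ and $r_j'=\Delta_j(\psi-\psi_j)$. By (a), both $\EE_{j-1}r_j^2$ and $\EE_{j-1}r_j'^2$ are at most $\EE_{j-1}(\EE_jE_j)^2$. By (b), we have $\EE_{j-1}[\Delta_j\phi_j\,\Delta_j\psi_j]\ge0$. Also,
\[ \Delta_j\phi\,\Delta_j\psi=\Delta_j\phi_j\,\Delta_j\psi_j+r_j\Delta_j\psi+r_j'\Delta_j\phi-r_jr_j'. \]
Since $\Var\phi,\Var\psi\le1/4$, it follows from \eqref{eq:errors} and Cauchy--Schwarz that
\[ \sum_j\EE[I_j\Delta_j\phi\,\Delta_j\psi]\ge-\sqrt{2k}-2k. \]
The remaining terms satisfy
\[ \sum_j\EE[(1-I_j)\Delta_j\phi\,\Delta_j\psi]=\EE[\one_{T<\infty}(\phi-\EE_T\phi)(\psi-\EE_T\psi)]\ge-k. \]
Adding the last two inequalities proves the lemma.
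\end{proof}

In both applications, the variables $\omega_j$ will be the unrestricted parts of the rows, and $E_j$ will be $\one_{f\ne f_j}$. The next two lemmas assume only that $\kappa\le1$.

\begin{lemma}\label{lem:champion}
For each non-empty $Y\subset[m]$ there is a function $\ch_Y$ of $t_Y$ with values in $Y$, called the \emph{champion} of $Y$, such that
\[ \Pr[f\in Y,\ f\ne\ch_Y]\le5\kappa^{1/4}. \]
\end{lemma}
\begin{proof}
Condition on $t_Y$, and put $k=\EE[\sqrt s\mid t_Y]$. Let $\ch_Y$ be the member of $Y$ most likely to win, breaking ties by label. Let $r$ be the probability that some other member of $Y$ wins. Add members of $Y$ to a set $B$, one at a time, until $\Pr[f\in B]\ge r/2$. The overshoot is at most $\Pr[f=\ch_Y]$, so $\Pr[f\in Y\setminus B]\ge r/2$ as well.

Put $\phi=\one_{f\in B}$ and $\psi=\one_{f\in Y\setminus B}$, and define $\phi_j,\psi_j$ in the same way from $f_j$. Once the other rows are fixed, so is $H_j$. If $H_j\cap Y=\emptyset$, then $\phi_j=\psi_j=0$. Otherwise $a=\tp_{H_j\cap Y}(x_j)$ is fixed too, and
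\[ \phi_j=\one_{a\in B}\prod_{d\in H_j\setminus Y}\one_{t_{jd}>t_{ja}}. \]
This is increasing in the unrestricted entries of row $j$, and the same is true of $\psi_j$. So condition (b) of Lemma~\ref{lem:harris} holds by Harris' inequality. As $\phi\psi=0$, that lemma gives $r^2/4\le5\sqrt k$. Thus $r\le5k^{1/4}$, and we finish by averaging over $t_Y$ with Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:comparisons}
We have $\sum_a\|g_a-P_ag_a\|^2\le40\kappa^{1/4}$.
\end{lemma}
\begin{proof}
For $a\in Y$, put $V_a(Y)=\EE\Var(g_a\mid\cF_a,t_Y)$. Condition on $t_Y$, let $a=\ch_Y$, and condition further on $\cF_a$. The rows are still independent. With the other rows fixed, $\one_{f_j=a}$ is constant as a function of row $j$, since it depends only on which entries precede $t_{ja}$. So Lemma~\ref{lem:harris} applies to $\phi=g_a$ and $\psi=1-g_a$. It shows that the conditional variance of $g_a$ is at most $5\sqrt\kappa$ on average. For the members of $Y$ other than the champion, we bound the conditional variance of $g_a$ by its conditional mean, and use Lemma~\ref{lem:champion}. Altogether,
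\[ \sum_{a\in Y}V_a(Y)\le5\sqrt\kappa+5\kappa^{1/4}\le10\kappa^{1/4}. \]

Now let $Y$ be a uniformly random subset of $[m]$. For $a\in Y$, put $Y'=([m]\setminus Y)\cup\{a\}$. Given $\cF_a$, the submatrices $t_{Y\setminus\{a\}}$ and $t_{[m]\setminus Y}$ are independent, so the Efron--Stein inequality gives
\[ \|g_a-P_ag_a\|^2\le V_a(Y)+V_a(Y'). \]
Conditioned on $a\in Y$, the sets $Y$ and $Y'$ have the same law. Hence $\|g_a-P_ag_a\|^2\le4\,\EE_Y[\one_{a\in Y}V_a(Y)]$. Summing over $a$ proves the lemma.
\end{proof}

From now until the end of Section~\ref{sec:proof} we assume \eqref{eq:assumption}, so that the bounds in Lemmas~\ref{lem:champion} and~\ref{lem:comparisons} are at most $\delta$. Let $\theta^*=(t_{i,f})_{i\in[n]}$ be the column of the winner. We show that it is not concentrated on a logarithmic scale.

\begin{lemma}\label{lem:spread}
Let $i\ne i'$, and let $I,I'$ be intervals of length $2\gamma\le2$. Then
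\[ \Pr[\log\theta^*_i\in I]\le2\gamma+\delta,\qquad \Pr[\log\theta^*_i\in I,\ \log\theta^*_{i'}\in I']\le4\gamma^2+5\delta. \]
\end{lemma}
\begin{proof}
Replace $f$ by $f_i$, at a cost of $\delta$, and condition on all rows except row $i$. Then $t_{i,f_i}$ is exponential, so its logarithm has density at most $1$. This gives the first bound. Moreover, $t_{i,f_i}$ is independent of $f_i$, and hence of $t_{i',f_i}$. So the second probability is at most
\[ \delta+2\gamma\Pr[\log t_{i',f_i}\in I']\le\delta+2\gamma(2\gamma+2\delta), \]
where we used the first bound for row $i'$.
\end{proof}

\subsection{Decomposition into three blocks}\label{sec:decomposition}
Distribute the alternatives among three groups $Y_1,Y_2,Y_3$, one at a time, always adding to the group that is currently least likely to contain the winner. Let $\alpha$ be the smallest of the three final probabilities. Each of the other two groups has probability at most $\alpha$ once its last member is removed. Since $f$ is $\epsilon$-far from all two-valued rules, $3\alpha\ge\epsilon$. Thus
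\[ \Pr[f\in Y_k]\ge50\tau\qquad(k=1,2,3). \]

The blocks $U_k=t_{Y_k}$ are independent. We say that $U_k$ \emph{beats} $U_l$ if $\ch_{Y_k\cup Y_l}\in Y_k$. This relation depends only on these two blocks, and exactly one of them beats the other. Let $\cE$ be the event that $f\in Y$ and $f\ne\ch_Y$ for at least one of the six sets $Y=Y_k$, $Y=Y_k\cup Y_l$. Then $\Pr[\cE]\le6\delta$. Outside $\cE$, the block containing the winner beats both of the others. In particular, the three blocks form a cycle with probability at most $6\delta$.

For a value $R$ of $U_3$ and $k\in\{1,2\}$, let $A_k(R)$ be the set of values of $U_k$ that $R$ beats. Put
\[ \lambda_k(R)=\Pr[U_k\in A_k(R)],\qquad A(R)=A_1(R)\times A_2(R). \]
Outside $\cE$, we have
\begin{equation}\label{eq:product}
(U_1,U_2)\in A(U_3)\iff f\in Y_3\iff f=\ch_{Y_3}.
\end{equation}
We call $R$ \emph{contested} if $\lambda_1(R),\lambda_2(R)\in[\tau,1-\tau]$, and we write $\cN$ for the set of contested values.

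\begin{lemma}\label{lem:contested}
The groups can be numbered so that $\Pr[U_3\in\cN]\ge6\tau$.
\end{lemma}
\begin{proof}
Let $\pi_k$ be the law of $U_k$ conditioned on $f\in Y_k$. Its density with respect to the unconditioned law is at most $1/(50\tau)$. Draw the three blocks independently from $\pi_1,\pi_2,\pi_3$. They form a cycle with probability at most $6\delta/(50\tau)^3\le1/4$, and otherwise one of them loses to both others. So we may number the groups so that the third block loses to both others with probability at least $1/4$.

For $k=1,2$, the probability that it loses to the $k$th block while having $\lambda_k>1-\tau$ is at most $\tau/(50\tau)$. By \eqref{eq:product}, the probability that it has $\min\{\lambda_1,\lambda_2\}<\tau$ is at most $(\tau+6\delta)/(50\tau)$. Hence $\pi_3(\cN)\ge1/8$, and so $\Pr[U_3\in\cN]\ge50\tau/8$.
\end{proof}

Let $\theta(R)$ be the column of $R$ belonging to its champion. Define
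\[ \err(R)=\|\one_{A(R)}-K_{\theta(R)}\one_{A(R)}\|^2,\qquad d_k(R,R')=\Pr[U_k\in A_k(R)\setminus A_k(R')]. \]
Part (a) of the next lemma is our counterpart of the rectangle argument in \cite{EFF}.

\begin{lemma}\label{lem:blocks}
Let $R,R'$ be independent copies of $U_3$.
\begin{enumerate}[(a)]
\item $\EE[d_1(R,R')\,d_2(R',R)]\le12\delta$.
\item $\EE[\err(R)]\le14\delta$.
\item Fix $\theta\in(0,\infty)^n$, $0<\gamma\le1$ and rows $i\ne i'$, and define closeness using $\theta$ and $\theta(R)$. Then
\begin{align*}
\Pr[R\in\cN\text{ and $i$ is $\gamma$-close}]&\le\tau^{-2}(2\gamma+7\delta),\\
\Pr[R\in\cN\text{ and $i,i'$ are both $\gamma$-close}]&\le\tau^{-2}(4\gamma^2+11\delta).
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
By independence, the expectation in (a) is the probability that $R$ beats $U_1$, $U_1$ beats $R'$, $R'$ beats $U_2$, and $U_2$ beats $R$. In this event, if $U_1$ beats $U_2$ then $(U_1,U_2,R)$ is a cycle. Otherwise $(U_1,U_2,R')$ is a cycle. This proves (a).

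For (b), let $a$ be the champion of $R$. By \eqref{eq:product}, $\one_{A(R)}=g_a$ outside $\cE$. Given $R$, the function $P_ag_a$ lies in the range of $K_{\theta(R)}$. So Lemma~\ref{lem:comparisons} gives $\EE[\err(R)]\le2\cdot6\delta+2\delta$.

For (c), note that $\Pr[A(R)]\ge\tau^2$ for $R\in\cN$. So by \eqref{eq:product}, every set $\Theta$ of columns satisfies
\[ \tau^2\Pr[R\in\cN,\ \theta(R)\in\Theta]\le\Pr[\theta^*\in\Theta]+6\delta. \]
Now apply Lemma~\ref{lem:spread}.
\end{proof}

We can now show that the sets $A(R)$ cluster as they would if they formed a chain.

\begin{lemma}\label{lem:cluster}
There are a value $R_0$ with $\err(R_0)\le\beta^2$ and a set $\cS\subset\cN$ with $\Pr[U_3\in\cS]\ge8\tau^2\eta$, such that every $R\in\cS$ satisfies
\[ \err(R)\le\beta^2\quad\text{and}\quad\Pr[A(R)\triangle A(R_0)]\le2\eta. \]
\end{lemma}
\begin{proof}
Let $R,R'$ be independent copies of $U_3$, and abbreviate $d_k=d_k(R,R')$ and $d_k'=d_k(R',R)$. Cover $[0,2]$ by at most $3/\eta$ intervals of length $\eta$. By Lemma~\ref{lem:contested} and Cauchy--Schwarz, with probability at least $12\tau^2\eta$ both $R$ and $R'$ are contested and have $\lambda_1+\lambda_2$ in the same interval. In that event,
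\begin{equation}\label{eq:bin}
|d_1+d_2-d_1'-d_2'|\le\eta.
\end{equation}
From these pairs, discard those for which one of $d_1d_2'$, $d_1'd_2$, $\err(R)$, $\err(R')$ exceeds $\beta^2$. By Lemma~\ref{lem:blocks} and Markov's inequality, the discarded pairs have probability $O(\delta/\beta^2)=O(\beta)$.

Each remaining pair has $\min\{d_1,d_2'\}\le\beta$ and $\min\{d_1',d_2\}\le\beta$. So it falls into one of the following cases:
\begin{enumerate}[(i)]
\item $d_1,d_1'\le\beta$;
\item $d_2,d_2'\le\beta$;
\item $d_1,d_2\le\beta$, or $d_1',d_2'\le\beta$.
\end{enumerate}
In case (iii), \eqref{eq:bin} gives $\Pr[A(R)\triangle A(R')]\le d_1+d_1'+d_2+d_2'\le\eta+4\beta\le2\eta$.

We claim that case (i) has probability $O(\beta/\tau^4)$. Fix $R$, and let $\phi=\one_{A_1(R)}$, so that $\Var\phi\ge\tau/2$. Averaging $\one_{A(R)}-K_{\theta(R)}\one_{A(R)}$ over $U_2$ gives $\lambda_2(R)(\phi-K_{\theta(R)}\phi)$. Hence
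\[ \|\phi-K_{\theta(R)}\phi\|^2\le\beta^2/\tau^2\le\beta. \]
The same holds for $R'$ and its own indicator. Therefore, in case (i), $\|\phi-K_{\theta(R')}\phi\|^2\le2\cdot2\beta+2\beta$. Take $\gamma=112\beta/\tau$, and let $C$ be the set of $\gamma$-close rows for $\theta(R)$ and $\theta(R')$. Lemma~\ref{lem:thresholds} gives $\sum_{S\not\subset C}\|\phi^S\|^2\le\tau/4$, and so
\[ \sum_{\emptyset\ne S\subset C}\|\phi^S\|^2\ge\tau/4. \]
On the other hand, by Lemma~\ref{lem:blocks}(c), the expectation over $R'$ of this sum times $\one_{R'\in\cN}$ is at most $\tau^{-2}(2\gamma+7\delta)=O(\beta/\tau^3)$. The claim follows from Markov's inequality. Case (ii) is symmetric.

As $\beta/\tau^4=c_1\tau^2\eta$ and $c_1$ is small, case (iii) has probability at least $8\tau^2\eta$. Choose a value $R_0$ of $R$ for which its conditional probability is at least this large, and let $\cS$ be the corresponding set of values of $R'$.
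\end{proof}

\subsection{Strong rows}\label{sec:strong}
We next show that the sets in the cluster depend on essentially one row.

\begin{lemma}\label{lem:row}
There is a voter $j$ such that for every $R\in\cS$,
\[ \Var\left(\EE[\one_{A(R)}\mid\text{the rows other than $j$}]\right)\le\tau^4/16. \]
\end{lemma}
\begin{proof}
Let $\phi=\one_{A(R_0)}$ and $\gamma=\tau^2\sqrt\eta/2$. Draw $R$ from the law of $U_3$ conditioned on $\cS$, and let $C$ be the set of $\gamma$-close rows for $\theta(R_0)$ and $\theta(R)$. By Lemma~\ref{lem:blocks}(c), any two given rows both lie in $C$ with probability at most
\[ \frac{\tau^{-2}(4\gamma^2+11\delta)}{8\tau^2\eta}\le\frac14. \]
So at most one row lies in $C$ with probability greater than $2/3$. Let $j$ be that row, or any row if there is none. Then $\Pr[S\not\subset C]\ge1/3$ for every $S\not\subset\{j\}$.

By Lemma~\ref{lem:cluster}, we always have
\[ \|\phi-K_{\theta(R_0)}\phi\|^2+\|\phi-K_{\theta(R)}\phi\|^2\le\beta^2+4\eta+2\beta^2\le5\eta. \]
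Averaging the conclusion of Lemma~\ref{lem:thresholds} over $R$ yields
\[ \sum_{S\not\subset\{j\}}\|\phi^S\|^2\le\frac{60\eta}\gamma=0.012\,\tau^4. \]
This bounds the variance of $\EE[\phi\mid\text{the rows other than $j$}]$. Finally, $\|\one_{A(R)}-\phi\|^2\le2\eta$ for $R\in\cS$, so the variance in the lemma is at most $0.024\,\tau^4+4\eta\le\tau^4/16$.
\end{proof}

Fix this voter $j$. We write $y$ for the matrix formed by the other rows of $t$, and $H(y)$ for the menu $H_j$.

\begin{lemma}\label{lem:rich}
Call $H(y)$ \emph{rich} if $\Pr[f_j\in Y_k\mid y]\ge\tau^4\eta/8$ for each $k=1,2,3$. Then $H(y)$ is rich with probability at least $\tau^2\eta$.
\end{lemma}
\begin{proof}
Fix $R\in\cS$. For $k=1,2$, let $p_k$ be the probability that $U_k\in A_k(R)$, given the rows of $U_k$ other than $j$. The variables $p_1,p_2$ are independent, with means $\lambda_1(R),\lambda_2(R)$. Lemma~\ref{lem:row} says that $\Var(p_1p_2)\le\tau^4/16$. Since $\Var(p_1p_2)\ge\lambda_2(R)^2\Var p_1$, we get $\Var p_1\le\tau^2/16$, and likewise for $p_2$. By Chebyshev's inequality, with probability at least $1/2$ we have
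\begin{equation}\label{eq:both}
p_1,p_2\in[\tau/2,1-\tau/2].
\end{equation}

Let $Z=(y,U_3)$. Call $Z$ \emph{good} if $U_3\in\cS$, \eqref{eq:both} holds for $R=U_3$, and $\Pr[\cE\text{ or }f\ne f_j\mid Z]\le\tau^2/8$. By Markov's inequality, $Z$ is good with probability at least $4\tau^2\eta-56\delta/\tau^2\ge2\tau^2\eta$.

Given a good $Z$, each of the following events has probability at least $\tau^2/4$: the block $U_3$ beats both others; it beats only $U_2$; it beats only $U_1$. Outside $\cE$, these events force $f\in Y_3$, $f\in Y_1$ and $f\in Y_2$ respectively. Hence $\Pr[f_j\in Y_k\mid Z]\ge\tau^2/8$ for every $k$.

Finally, $\Pr[Z\text{ is good}\mid y]\ge\tau^2\eta$ on a set of $y$ of probability at least $\tau^2\eta$. For every such $y$, the menu is rich.
\end{proof}

\subsection{Culmination of the proof}\label{sec:culmination}
It remains to pass from a menu which is sometimes rich to one which is almost always nearly the same. In this subsection, $\sigma,\sigma_1,\sigma_2,\sigma_3$ are independent copies of the ranking $x_j$, and $\cF_a$ and $P_a$ refer to the matrix $y$ alone. Let $y^a$ be obtained from $y$ by resampling it conditionally on $\cF_a$. For non-empty sets $H,H'$, define
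\[ D(H,H')=\Pr[\tp_H(\sigma)\ne\tp_{H'}(\sigma)],\qquad D_a(H,H')=\Pr[\one_{\tp_H(\sigma)=a}\ne\one_{\tp_{H'}(\sigma)=a}]. \]

\begin{lemma}\label{lem:menus}
We have $\sum_a\EE\,D_a(H(y),H(y^a))\le6\delta$. Moreover, for all $a,H,H'$,
\[ \Pr[\tp_H(\sigma)=a]\cdot D(H,H')\le2D_a(H,H'). \]
\end{lemma}
\begin{proof}
Keeping row $j$ fixed, the passage from $y$ to $y^a$ changes $g_a$ with probability $2\,\EE\Var(g_a\mid\cF_a,\text{row }j)$. By Lemma~\ref{lem:comparisons}, and since conditioning on more can only reduce the expected variance, these probabilities sum to at most $2\delta$. Also $\sum_a\Pr[g_a\ne\one_{f_j=a}]\le2\delta$. Using this at both $y$ and $y^a$ gives the first assertion.

The second assertion is immediate unless $a\in H\cap H'$. In that case, let $h,h',v$ be the total weights that voter $j$ gives to $H$, $H'$ and $H\cup H'$. Then
\[ D=\frac{(v-h)+(v-h')}v,\qquad D_a=w_{ja}\left(\frac1h+\frac1{h'}-\frac2v\right). \]
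Putting $h_0=\min\{h,h'\}$, we have $D\le2(v-h_0)/v$, and so
\[ D_a\ge\frac{w_{ja}}{h_0}\cdot\frac{v-h_0}{v}\ge\frac{w_{ja}}{h}\cdot\frac D2.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $T(y)=(T_1(y),T_2(y),T_3(y))$ by $T_k(y)=\tp_{H(y)}(\sigma_k)$. For fixed $\sigma_1,\sigma_2,\sigma_3$ and distinct $a,b,c$, let $\phi_{abc}(y)$ be the indicator of $T(y)=(a,b,c)$. Being an indicator, it satisfies
\[ \|\phi_{abc}-P_a\phi_{abc}\|^2=\Pr[\phi_{abc}(y)=1,\ \phi_{abc}(y^a)=0]. \]
Sum over all distinct $a,b,c$ and average over the three rankings. By Lemma~\ref{lem:menus} and the independence of the rankings, the result is at most
\[ \sum_a\Pr[T_1(y)=a,\ T(y^a)\ne T(y)]\le\sum_a\EE\left[D_a+2\cdot2D_a\right]\le30\delta, \]
where $D_a=D_a(H(y),H(y^a))$. By symmetry, the same bound holds with $P_b$ or $P_c$ in place of $P_a$. Let $y'$ be an independent copy of $y$. Lemma~\ref{lem:gap}, applied to the matrix $y$, now gives
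\begin{equation}\label{eq:final}
\Pr[T(y)\text{ has distinct entries and }T(y')\ne T(y)]=\EE_{\sigma_1,\sigma_2,\sigma_3}\sum_{a,b,c}\Var\phi_{abc}=O(\delta).
\end{equation}

Suppose that $H(y)$ is rich. Whatever $\sigma_1$ and $y'$ are, with probability at least $(\tau^4\eta/8)^2$ the entries $T_2(y)$ and $T_3(y)$ fall in the two groups not containing $T_1(y)$. So \eqref{eq:final} implies that
\[ \Pr[H(y)\text{ is rich and }T_1(y')\ne T_1(y)]=O\left(\frac{\delta}{\tau^8\eta^2}\right). \]
By Lemma~\ref{lem:rich}, there is a fixed set $H_0$ such that
\[ \Pr[\tp_{H(y')}(\sigma_1)\ne\tp_{H_0}(\sigma_1)]=O\left(\frac\delta{\tau^{10}\eta^3}\right)=O(c_1^3\tau^8). \]
The left-hand side is the distance from $f_j$ to the dictatorship $\tp_{H_0}(x_j)$. Hence $f$ is within $\delta+O(c_1^3\tau^8)<\epsilon$ of a dictatorship. This contradiction refutes \eqref{eq:assumption}.
\end{proof}

\section{Tight bounds for uniform rankings}\label{sec:uniform}
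We now take all the weights to be equal, and prove Theorem~\ref{thm:uniform}. To handle rules which are close to a manipulable two-valued rule, we need the directed isoperimetric inequality of Khot, Minzer and Safra \cite[Theorem 1.9]{KMS}. We use the form without logarithmic factors, due to Pallavoor, Raskhodnikova and Waingarten \cite{PRW}.

\begin{classic}[\cite{KMS,PRW}]
Let $G\colon\{0,1\}^n\to\{0,1\}$. Assign each edge of the cube along which $G$ decreases to one of its two endpoints, and let $I(z)$ be the number of edges assigned to $z$. Then, under the uniform measure, $G$ is within distance $O(\EE\sqrt I)$ of an increasing Boolean function.
\end{classic}

\begin{lemma}\label{lem:two}
If $f$ is $\epsilon$-far from every strategyproof rule, then $\kappa=\Omega(\epsilon^{216})$ for every choice of menus.
\end{lemma}
\begin{proof}
We may assume that $\kappa\le1$. Dictatorships are strategyproof, so by Theorem~\ref{thm:main} we may also assume that $r=\Pr[f\notin\{a,b\}]<\epsilon/40$ for some $a\ne b$. Put $\delta'=40\kappa^{1/4}$. By Lemma~\ref{lem:comparisons}, we have $\|g_a-P_ag_a\|^2\le\delta'$. Since $\|g_a-(1-g_b)\|^2=r$, we also have $\|g_a-P_bg_a\|^2\le2\delta'+2r$. As $g_a$ is an indicator, Lemma~\ref{lem:gap} gives
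\[ \EE|g_a-Q_{ab}g_a|=2\|g_a-Q_{ab}g_a\|^2\le24\delta'+16r. \]

Encode the profile as $(z,\omega)$, where $z=x^{ab}$ and $\omega$ is the profile with the names of $a$ and $b$ erased. Then $z$ is uniform and independent of $\omega$. Raising $z_j$ moves $a$ up into the place of $b$, which cannot turn $\one_{f_j=a}$ from $1$ to $0$. So any edge in direction $j$ along which $g_a(\cdot,\omega)$ decreases has an endpoint where $f\ne f_j$. Assign the edge to such an endpoint. The theorem above provides increasing Boolean functions $G_\omega$ with $\EE|g_a(z,\omega)-G_\omega(z)|=O(\kappa)$.

Let $\bar G=\EE_\omega G_\omega$. Then $\EE|Q_{ab}g_a-\bar G(z)|=O(\kappa)$, and so $\EE|g_a-\bar G(z)|\le24\delta'+16r+O(\kappa)$. Because $g_a$ is $\{0,1\}$-valued, the left-hand side is the average over $\omega'$ of $\Pr[g_a\ne G_{\omega'}(z)]$. So some $G=G_{\omega'}$ obeys the same bound. The rule which elects $a$ if $G(x^{ab})=1$, and $b$ otherwise, is strategyproof. Hence $\epsilon\le17r+O(\kappa^{1/4})$, which gives $\kappa=\Omega(\epsilon^4)$.
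\end{proof}

To treat manipulation power, we use the following one-voter estimate. (A one-voter theorem for a different measure of manipulability appears in \cite{MR}.)

\begin{lemma}\label{lem:one}
There is a choice of menus for which $\Pr[f\ne f_j]\le2mM_j(f)$ for every $j$.
\end{lemma}
\begin{proof}
Fix the rankings of the voters other than $j$, and let $h(\sigma)$ be the winner when $j$ reports $\sigma$. Let $\mu_b=\Pr[h(\sigma)=b]$, and let $q_b$ be the probability that $\sigma$ places $b$ above $h(\sigma)$. A random misreport is profitable with probability $\sum_b\mu_bq_b$. Take $H_j=\{b:\mu_b\ge1/(2m)\}$, which is non-empty.

If $b\notin H_j$, then $q_b\ge1/m-\mu_b\ge1/(2m)$, since $b$ is ranked first with probability $1/m$. Therefore
\[ \Pr[h\ne\tp_{H_j}]\le\sum_{b\notin H_j}\mu_b+\sum_{b\in H_j}q_b\le2m\sum_b\mu_bq_b. \]
Now average over the other voters.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
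Parts (a) and (b) follow from Lemma~\ref{lem:two} just as Corollary~\ref{cor:main} followed from Theorem~\ref{thm:main}. For (c), the menus of Lemma~\ref{lem:one} satisfy $\kappa\le\EE s\le2m\sum_jM_j(f)$, and we apply Lemma~\ref{lem:two} again.

To see that (a) is tight, consider plurality among three fixed alternatives, with ties broken in a fixed order. Manipulation requires two of the three scores to differ by at most $2$, which has probability $O(1/\sqrt n)$. As $n\to\infty$, the winner becomes uniform among the three, and independent of any single ranking. So the rule is $(1/3-o(1))$-far from all dictatorships and two-valued rules, and hence from all strategyproof rules. None of these estimates involves $m$.

For (b) and (c), let voter 2 choose between the two favourites of voter 1. Only voter 1 can manipulate, and only by getting her first choice elected. So at most one voter can manipulate, and $\sum_jM_j(f)\le2/m$. This rule agrees with a dictatorship of voter 1 with probability at most $1/2$. It agrees with any other dictatorship, or with any two-valued rule, with probability at most $2/m\le2/3$. So it is $1/3$-far from all strategyproof rules.
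\end{proof}

\begin{remark}
The second example is neutral, so (b) and (c) remain tight among neutral rules.
\end{remark}

\section{Conclusion}
\subsection*{Remarks and open questions}
The exponent $216$ is surely far from the truth, and it is larger than the exponents in the bounds that depend on $m$. It cannot be reduced below $2$. To see this, take two disjoint committees of $k$ voters with uniform rankings. Elect $b$ if the first committee unanimously prefers $b$ to $a$. Failing that, elect $c$ if the second unanimously prefers $c$ to $a$, and otherwise elect $a$. Here $\epsilon=\Theta(2^{-k})$, while manipulation is possible with probability only $O(k4^{-k})$, and by at most $k$ voters. Is $2$ the correct exponent, with a constant independent of $m$?

For general weights, Theorem~\ref{thm:main} measures distance from all two-valued rules, as do \cite{FKKN} and \cite{IKM}. We have replaced these by the strategyproof ones only for uniform rankings, because the inequality quoted in Section~\ref{sec:uniform} concerns the uniform measure. It would be interesting to remove this restriction, and to treat distributions outside the Plackett--Luce family, such as the Mallows model.

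Finally, our example for Theorem~\ref{thm:uniform}(a) is not neutral when $m>3$. Isaksson, Kindler and Mossel suggested that for neutral rules the correct bound might even increase with $m$. We have shown that it need not decrease, but we do not know whether it grows when $n$ is large.

\end{document}
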